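\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\stwo}{\mathbb S^2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\res}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
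\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}

\title[Singular sets of weak limits]{Singular sets of weak limits of smooth harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a weak limit of smooth harmonic maps with bounded energy, in any dimension $n\ge3$, can be singular on a set of positive $(n-2)$-dimensional measure. In fact, we determine all pairs of closed subsets of a flat codimension-two torus that arise as the blow-up set of such a sequence and the singular set of its limit. A single compact K\"ahler target realizes all of them. In dimension three we also construct a blow-up set of positive length that meets every geodesic segment in a finite set.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of $\R^n$ or a flat $n$-torus, with $n\ge3$, and let $N$ be a closed Riemannian manifold. Throughout, $m=n-2$. A map in $W^{1,2}(\Omega,N)$ is \emph{weakly harmonic} if the energy $\int|du|^2$ is critical at it under variations of its values. It is \emph{stationary} if the energy is also critical under variations of the domain. Smooth harmonic maps are stationary. We write $\sing u$ for the complement of the largest open set on which $u$ has a smooth representative.

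Every sequence of stationary harmonic maps with bounded energy has a subsequence for which
\begin{equation}\label{eq:conv}
u_k\weakto u\ \text{ in }W^{1,2},\qquad
|du_k|^2\,dx\weakto\mu=|du|^2\,dx+\nu\ \text{ as measures}.
\end{equation}
We call a sequence \emph{convergent} if \eqref{eq:conv} holds. The measure $\nu\ge0$ is its \emph{defect measure}, and $\Sigma=\spt\nu\cup\sing u$ is its \emph{blow-up set}.

\subsection{Background}

Schoen~\cite{Sch} proved that a weak limit $u$ of smooth harmonic maps is smooth outside a closed set of locally finite $\cH^{n-2}$-measure. Lin~\cite{Lin} treated stationary sequences and showed that $\Sigma$ is $(n-2)$-rectifiable. The density of $\nu$ is the total energy of finitely many harmonic spheres, by Lin--Rivi\`ere~\cite{LR} for round targets and by Naber--Valtorta~\cite{NV} in general.

Less is known about the limit map. For a stationary map, Evans~\cite{Ev} and Bethuel~\cite{Be} proved the stronger bound
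\begin{equation}\label{eq:null}
\cH^{n-2}(\sing u)=0.
\end{equation}
Li--Tian~\cite{LT} conjectured that stationarity passes to weak limits, which would give \eqref{eq:null} for every limit. Ding--Li--Li~\cite{DLL} disproved this with a sequence of singular maps, and Li--Wang~\cite{LW} recently showed that even a tangent map can be nonstationary. The limits in both papers, however, have singular sets of codimension three. In another direction, Jiang--Li--Yu~\cite{JLY} realized every compact null subset of a circle in $\T^3$ as the singular set of a stationary map, for a target metric depending on the set. This disproved the codimension-three conjecture. Their maps also satisfy \eqref{eq:null}, as they must.

This leaves a gap between the bound of Schoen and that of Evans and Bethuel. \emph{Does \eqref{eq:null} hold for weak limits of smooth harmonic maps?} Equivalently, does the limit extend smoothly across almost every point of the blow-up set? As far as we know, this has remained open, even for limits of stationary maps. The corresponding removability problem for limits of Yang--Mills connections is discussed in \cite{Tian,TT}. The discontinuous weakly harmonic maps of Rivi\`ere~\cite{Riv} do not decide the question: their singular sets are too large for them to be such limits.

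\subsection{Main Theorem}

The answer is no, and we describe exactly which sets occur in the flat case. Write $\T^n=\R^n/\Z^n=\T^2\times\T^m$ and $P=\{0\}\times\T^m$. Interiors and boundaries of subsets of $P$ are taken relative to $P$.

\begin{theorem}\label{thm:main}
For each $n\ge3$ there is a compact K\"ahler manifold $(X,h)$ such that, for all closed sets $S,\Sigma\subset P$, the following are equivalent.
\begin{enumerate}
\item[(a)] $S$ has empty interior and $\p\Sigma\subset S\subset\Sigma$.
\item[(b)] Some convergent sequence of smooth harmonic maps $\T^n\to(X,h)$ has blow-up set $\Sigma$, and its limit has singular set $S$.
\item[(c)] The same holds for some convergent sequence of stationary harmonic maps from $\T^n$ into some closed Riemannian manifold.
\end{enumerate}
In particular, for every $\e>0$ there is a weak limit $u$ of smooth harmonic maps $\T^n\to(X,h)$ with bounded energy such that $\sing u\subset P$ and
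\[
\cH^{n-2}(\sing u)>(1-\e)\,\cH^{n-2}(P).
\]
\end{theorem}

\begin{remark}
The target is the product of an abelian variety with $\CP^1\times\CP^1$. Its metric does not depend on $S$ or $\Sigma$, and can be chosen arbitrarily $C^\infty$-close to the standard product metric. Restricting the maps gives examples on Euclidean balls. The metric is not real analytic, and we prove no existence statement for analytic targets or round spheres.
\end{remark}

The condition that $S$ have empty interior comes from a general fact. Although regularity almost everywhere fails, regularity on a dense open set survives.

\begin{theorem}\label{thm:baire}
Let $u$ be the limit of a convergent sequence of stationary harmonic maps $\Omega\to N$, and let $M\subset\Omega$ be an embedded $C^1$ submanifold of dimension $n-2$. Then $M\cap\sing u$ has empty interior in $M$.
\end{theorem}

Finally, a blow-up set need not be contained in countably many minimal submanifolds, even up to a null set.

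\begin{theorem}\label{thm:curved}
There is a convergent sequence of smooth harmonic maps from a flat three-torus into a compact K\"ahler manifold such that $\sing u=\Sigma$, $\cH^1(\Sigma)>0$, and $\Sigma$ meets every geodesic segment in a finite set.
\end{theorem}

Our construction resembles that of Li--Wang~\cite{LW}, from whom we take the use of an exact change of K\"ahler form. They use a family of holomorphic spheres that degenerates, in the local form $wt=a$, to a principal component and bubbles. They let the parameter $a$ vary over the domain, and add an exact term to the K\"ahler form so that the forces balance on every smooth fiber. The weak limit then retains only the principal component. In their example $a$ is a coordinate, and vanishes on a null set. Here it will vanish, in the limit, on an arbitrary closed set.

We also borrow three devices from Jiang--Li--Yu~\cite{JLY}: an exponentially flat bubble scale, its correction by radial integration, and the metric correction that makes a graph harmonic. They observe that the construction of their sphere-valued map needs only a set with empty interior. It does not provide an approximating sequence of smooth harmonic maps. The new points here are estimates that hold uniformly over a class of nonanalytic scales, the passage to a K\"ahler potential, and the construction of one metric for all the maps at once. The use of flat perturbations of a metric to prescribe singular behavior goes back at least to White~\cite{Wh}; see also Simon~\cite{Si}.

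\subsection{Strategy of the proof}

For $a>0$, consider the holomorphic sphere
\begin{equation}\label{eq:Gamma}
\Gamma_a(w)=\frac{(2aw,\ a^2-|w|^2)}{a^2+|w|^2}\in\stwo\subset\C\times\R,\qquad w\in\C.
\end{equation}
It takes the value $o_+=(0,1)$ at $w=0$, and converges to $o_-=(0,-1)$ elsewhere as $a\to0$. In a stereographic coordinate $t$ centered at $o_-$, its graph is the curve $wt=a$.

Given a closed set $K\subset\T^m$, we substitute for $a$ a positive function $\lambda_k(y)$ that tends to zero exactly on $K$. Over $K$ the bubble is lost in the limit, while over the complement it survives. The limit is therefore discontinuous along $\{0\}\times\p K$.

The map $\Gamma_{\lambda_k(y)}(w)$ is not harmonic. We first correct it so that every derivative of its tension is $O(\lambda_k^{1/2})$. We then cancel the remaining tension by an exact change of K\"ahler form, which depends on $k$ and $K$. Only countably many maps are needed for all $K$ together, and they form a tree. The corresponding potentials converge so quickly along the tree that they are slices of one smooth function on a target with an additional factor.

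\subsection{Organization}

Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:family} corrects the degenerating family, and Section~\ref{sec:maps} builds the target and the harmonic maps. In Section~\ref{sec:limits} we identify the limits and prove Theorems~\ref{thm:main} and~\ref{thm:baire}. Theorem~\ref{thm:curved} is proved in Section~\ref{sec:curved}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stress and tension}

For a map $u:\Omega\to(N,h)$, put $T(u)=u^*h-\frac12(\tr u^*h)I$. A weakly harmonic map is stationary exactly when $\diver T(u)=0$ in distributions. If $u$ is smooth, with tension field $\tau(u)$, then
\begin{equation}\label{eq:stress}
\p_iT_{ij}(u)=h(\tau(u),\p_ju).
\end{equation}
Repeated indices are summed.

We identify $\CP^1$ with the unit sphere $\stwo\subset\R^3$, with complex structure $JV=z\times V$ at $z$. The \emph{residual} of a smooth map $v:\Omega\to\stwo$ is the triple $\res(v)=(\tau,F,G)$ given by
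\begin{equation}\label{eq:residual}
\tau=\Delta v+|dv|^2v,\qquad F_j=\langle\tau,\p_jv\rangle,\qquad G_j=\langle\tau,J\p_jv\rangle.
\end{equation}

\subsection{Limits of stationary maps}

Consider a convergent sequence of stationary harmonic maps. By \cite[Section~1]{Lin}, the ratio $r^{-m}\mu(B_r(x))$ is nondecreasing in $r$. Hence the density
\[
\Theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_mr^m}
\]
exists and is upper semicontinuous; here $\omega_m$ is the volume of the unit $m$-ball. Moreover, $\Sigma=\{\Theta>0\}$, and this set has locally finite $\cH^m$-measure. It therefore has zero capacity. Since $u$ is smooth and harmonic off $\Sigma$, it is weakly harmonic in $\Omega$.

We use two further results.
\begin{enumerate}
\item[(R1)] If $\Theta\ge t$ on a Borel set $A$, then $\mu(A)\ge t\,\cH^m(A)$ \cite[Theorem~2.56]{AFP}.
\item[(R2)] There is $\e_1=\e_1(n,N)>0$ such that a weakly harmonic map on a ball $B$ is smooth in $B$ whenever
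\[
\sup_{x\in B,\ r>0}r^{-m}\int_{B_r(x)\cap B}|du|^2<\e_1.
\]
This is \cite[Theorem~1.1]{RS}, combined with the smoothness of continuous weakly harmonic maps. Stationarity is not assumed.
\end{enumerate}

\subsection{Exact changes of a K\"ahler form}

Let $h_0$ be a K\"ahler metric and $\Psi$ a smooth real function. Adding $i\p\bar\p\Psi$ to the K\"ahler form changes $h_0$ into
\begin{equation}\label{eq:hPsi}
h_\Psi(V,V)=h_0(V,V)+\tfrac12\bigl(\nabla^2\Psi(V,V)+\nabla^2\Psi(JV,JV)\bigr),
\end{equation}
where $\nabla$ is the connection of $h_0$. On a compact manifold, $h_\Psi$ is a K\"ahler metric when $\|\Psi\|_{C^2}$ is small.

\section{A degenerating family with flat residual}\label{sec:family}

The goal of this section is Proposition~\ref{prop:family}, which corrects the family $\Gamma_{\lambda(y)}$ with estimates that are uniform as $\lambda$ degenerates.

\subsection{The family and its equation}

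Write $x=(w,y)\in\T^2\times\T^m$, and let $r$ be the distance from $w$ to $0$. We regard $w$ as a complex number when $r<1/2$. Fix constants $A_\alpha$, indexed by the nonzero multi-indices; they will be specified in Section~\ref{sec:tree}. A smooth function $\delta:\T^m\to(0,1/4]$ is \emph{admissible} if
\[
|\p^\alpha\delta|\le A_\alpha\delta^{-|\alpha|}\qquad\text{for all }\alpha\ne0.
\]
For such a function, set
\[
\lambda=\exp(-\delta^{-n}),\qquad q=r^2,\qquad p=q+\lambda^2,\qquad\rho=p^{1/2}.
\]
Note that $p\le1$. In this section, constants $C$ and exponents $M$ never depend on the admissible function $\delta$. We have $\lambda\delta^{-M}\le C\lambda^{1/2}$ for every $M$.

We seek a map of the form $v=\Gamma_a(w)$, where $a=\lambda e^{-f}$ and $f=f(q,y)$ is real. Its stereographic coordinate is $Z=w/a=we^\varphi$, with $\varphi=f-\log\lambda$. Since $\sum_i(\p_iw)^2=0$ and $\nabla w\cdot\nabla\varphi=2w\varphi_q$,
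\[
\Delta Z=Z(\Delta\varphi+|\nabla\varphi|^2+4\varphi_q),\qquad
\sum_i(\p_iZ)^2=Z^2(|\nabla\varphi|^2+4\varphi_q).
\]
In this coordinate the tension is $\Delta Z-2\bar Z(1+|Z|^2)^{-1}\sum_i(\p_iZ)^2$. It follows that
\begin{equation}\label{eq:tension}
\tau(v)=\cN(f)\,W,\qquad
W=-a\,\p_a\Gamma_a(w)=\frac{(2aw(a^2-q),\ -4a^2q)}{(a^2+q)^2},
\end{equation}
where
\begin{equation}\label{eq:N}
\begin{aligned}
\cN(f)&=4qf_{qq}+4(1+b(f))f_q+4b(f)\,qf_q^2+\Delta_y\varphi+b(f)|\nabla_y\varphi|^2,\\
b(f)&=\frac{\lambda^2-qe^{2f}}{\lambda^2+qe^{2f}}.
\end{aligned}
\end{equation}
As $1+b(0)=2\lambda^2/p$, the leading linear part of $\cN$ is
\[
\cL f=4qf_{qq}+\frac{8\lambda^2}{p}f_q=\frac{4p^2}{q}\,\p_q\Bigl(\frac{q^2}{p^2}f_q\Bigr).
\]

To keep track of uniformity, we consider families $f=(f_\delta)$ of smooth functions on $[0,1/9]\times\T^m$, indexed by the admissible $\delta$. For $j\in\Z$, we write $f\in\cO^j$ if for all $i,\beta$ there are $C,M$ such that
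\[
|\p_q^i\p_y^\beta f|\le Cp^{j-i}\delta^{-M}.
\]
The product and chain rules give the following facts.
\begin{itemize}
\item $\cO^{j+1}\subset\cO^j$, $\ \cO^j\cO^l\subset\cO^{j+l}$, $\ \p_q\cO^j\subset\cO^{j-1}$, and $\p_y\cO^j\subset\cO^j$.
\item $p^j\in\cO^j$, $\ q,\lambda^2\in\cO^1$, and $\log\lambda,\log p,\log\delta\in\cO^0$. In particular, $\cL\cO^{j+1}\subset\cO^j$.
\item If finitely many families in $\cO^0$ take values in a fixed compact set, then any smooth function of them lies in $\cO^0$.
\item A family in some $\cO^j$ that is supported in $\{p\ge\e\delta^L\}$, for fixed $\e>0$ and $L$, lies in every $\cO^l$.
\end{itemize}

\subsection{Two lemmas on the radial equation}

The first lemma inverts $\cL$ by integrating outward from $q=0$; compare the Volterra operator in \cite[Section~3]{JLY}.

\begin{lemma}\label{lem:inverse}
Let $g\in\cO^j$ with $j\ge0$. Define $\cR g$ by $\cR g(0,y)=0$ and
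\[
\p_q(\cR g)(q,y)=\frac{p^2}{4}\int_0^1t\,(p^{-2}g)(tq,y)\,dt.
\]
Then $\cL\cR g=g$ and $\cR g\in\cO^{j+1}$.
\end{lemma}

\begin{proof}
The definition says that $4q^2p^{-2}\p_q\cR g=\int_0^qs\,(p^{-2}g)(s,y)\,ds$, so $\cL\cR g=g$. Let $H$ be the integral in the statement, and put $p_t=tq+\lambda^2$. Then $tp\le p_t\le p$. Since $p^{-2}g\in\cO^{j-2}$,
\[
|\p_q^i\p_y^\beta H|\le C\delta^{-M}\int_0^1t^{1+i}p_t^{\,j-2-i}\,dt
\le C\delta^{-M}p^{j-1-i}\int_0^1\frac{dt}{p_t}.
\]
The last integral is at most $\lambda^{-2}\le2/p$ if $q\le\lambda^2$. Otherwise it equals $q^{-1}\log(p/\lambda^2)\le4\delta^{-n}/p$. Thus $H\in\cO^{j-2}$ and $\p_q\cR g\in\cO^j$. Integrating in $q$, and using $j\ge0$, we obtain $\cR g\in\cO^{j+1}$.
\end{proof}

The second lemma shows that all other terms of $\cN$ are of higher order.

\begin{lemma}\label{lem:nonlinear}
Let $f\in\cO^1$ and $g\in\cO^{j+1}$ with $j\ge0$, and assume $|f|\le1$ and $|f+g|\le1$. Then
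\[
\cN(f+g)-\cN(f)-\cL g\in\cO^{j+1}.
\]
Moreover, $\cN(0)\in\cO^0$.
\end{lemma}

\begin{proof}
With $\omega=q/p\in\cO^0$, we have
\[
b(f)=\frac{1-\omega-\omega e^{2f}}{1-\omega+\omega e^{2f}},
\]
a smooth function of $(\omega,f)\in[0,1]\times[-1,1]$. By the fundamental theorem of calculus,
\[
b(f)\in\cO^0,\qquad b(f+g)-b(0)\in\cO^1,\qquad b(f+g)-b(f)\in\cO^{j+1}.
\]
Now
\[
\cN(f)-\cL f=4(b(f)-b(0))f_q+4b(f)qf_q^2+\Delta_y\varphi+b(f)|\nabla_y\varphi|^2,
\]
where $f_q,\varphi\in\cO^0$. When $f$ is replaced by $f+g$, the first term changes by
\[
4(b(f+g)-b(f))f_q+4(b(f+g)-b(0))g_q\in\cO^{j+1}.
\]
The changes in the other terms are sums of products of an element of $\cO^0$ with one of $b(f+g)-b(f)$, $qg_q$, $\nabla_yg$, $\Delta_yg$. These all lie in $\cO^{j+1}$. Taking $f=0$ in \eqref{eq:N} gives the last assertion.
\end{proof}

\subsection{The corrected family}

\begin{proposition}\label{prop:family}
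To each admissible $\delta$ one can assign a smooth map $v=v_\delta:\T^n\to\stwo$ with the following properties. The constants do not depend on $\delta$, and $\gamma$ denotes any multi-index in $x$.
\begin{enumerate}
\item[(i)] $v=o_+$ on $P$, $\ v=o_-$ where $r\ge1/4$, and
$|\p^\gamma(v-o_-)|\le C_\gamma\lambda^{1/2}\rho^{-1-|\gamma|}$.
\item[(ii)] $|\p^\gamma\res(v)|\le C_\gamma\lambda^{1/2}$.
\item[(iii)] For every $y\in\T^m$,
\[
\int_{\T^2}\Bigl|\,|dv|^2-\frac{8\lambda^2}{(r^2+\lambda^2)^2}\Bigr|\,dw\le C\lambda(y).
\]
\item[(iv)] If $\delta=\delta'$ on an open set $U\subset\T^m$, then $v_\delta=v_{\delta'}$ on $\T^2\times U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$.

We first solve $\cN(f)=0$ to infinite order, by Borel's method. We construct families $g_j\in\cO^{j+1}$, $j\ge0$, vanishing for $q\ge1/64$, such that
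\begin{equation}\label{eq:borel}
|\p_q^i\p_y^\beta g_j|\le2^{-j-1}p^{j+1/2-i}\qquad\text{if }i+|\beta|\le j,
\end{equation}
and such that $f_j=g_0+\dots+g_{j-1}$ satisfies $\cN(f_j)\in\cO^j$. Note that \eqref{eq:borel} forces $|f_j|\le1$. For $f_0=0$, the condition on $\cN(f_0)$ holds by Lemma~\ref{lem:nonlinear}.

Given $f_j$, set
\[
g_j=-\chi\Bigl(\frac{p}{\e\delta^L}\Bigr)\,\cR\cN(f_j),
\]
with $\e\le1/64$ and $L\ge0$ to be chosen. The cutoff is a fixed function, with bounded derivatives, of $\log p-L\log\delta-\log\e$. It therefore lies in $\cO^0$, with constants independent of $\e$ and exponents independent of both $\e$ and $L$. By Lemma~\ref{lem:inverse}, $g_j\in\cO^{j+1}$ and
\[
|\p_q^i\p_y^\beta g_j|\le C_Lp^{j+1-i}\delta^{-M}\qquad\text{for }i+|\beta|\le j,
\]
where $M$ is independent of $\e,L$, and $C_L$ is independent of $\e$. On the support of $g_j$ we have $p^{1/2}\le\e^{1/2}\delta^{L/2}$. Taking $L=2M$, and then $\e$ small, gives \eqref{eq:borel}. These choices depend on $j$, but not on $\delta$.

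The family $\cL g_j+\cN(f_j)$ lies in $\cO^j$ and is supported in $\{p\ge\e\delta^L/2\}$. Hence it lies in $\cO^{j+1}$. Lemma~\ref{lem:nonlinear} now gives $\cN(f_{j+1})\in\cO^{j+1}$, which completes the induction.

By \eqref{eq:borel}, the series $f=\sum_jg_j$ converges smoothly, and $|f|\le1$. Also $f-f_j\in\cO^{j+1}$ for every $j$. Indeed, for a given derivative, \eqref{eq:borel} bounds all but finitely many terms of the tail, and each remaining term lies in $\cO^{j+1}$. In particular $f\in\cO^1$. Applying Lemma~\ref{lem:nonlinear} to $f_j$ and $f-f_j$, we find
\begin{equation}\label{eq:flat}
\cN(f)\in\cO^j\qquad\text{for every }j.
\end{equation}

Define $v$ by formula \eqref{eq:Gamma} with
\[
a=\chi(16q)\,\lambda e^{-f}
\]
for $r\le1/3$, and put $v=o_-$ for $r\ge1/4$. The two definitions agree, and $v=o_+$ on $P$. Every operation above is local in $y$, so (iv) holds.

Where $q\ge1/64$, we have $f=0$. There $v-o_-$ and each of its derivatives is $O(\lambda\delta^{-M})$, which gives (i) and (ii) in this region.

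Where $q\le1/32$, we have $a=\lambda e^{-f}$. A family in $\cO^j$, viewed as a function of $x$, has $\p^\gamma$-derivative $O(\rho^{2j-|\gamma|}\delta^{-M})$. Each of $v-o_-$ and $W$ is $\lambda/\rho$ times a smooth function of $(w/\rho,\lambda/\rho,f)$, and these variables range over a fixed compact set on which the denominators do not vanish. Consequently
\[
|\p^\gamma(v-o_-)|+|\p^\gamma W|\le C\lambda\rho^{-1-|\gamma|}\delta^{-M},
\]
which proves (i). By \eqref{eq:tension} and \eqref{eq:flat}, for all $\gamma$ and $l$ there are $C,M$ with $|\p^\gamma\tau|\le C\lambda\rho^l\delta^{-M}$. This absorbs the negative powers of $\rho$ coming from $dv$ in \eqref{eq:residual}, and (ii) follows.

Finally, for $q\le1/32$,
\[
|dv|^2=\frac{4\sum_i|\p_iZ|^2}{(1+|Z|^2)^2}
=\frac{4a^2}{(a^2+q)^2}\bigl(2+4q\varphi_q+q|\nabla\varphi|^2\bigr).
\]
The first factor is $4\lambda^2p^{-2}(1+O(|f|))$, and the second is $2+O(p\delta^{-M})$. Since $|f|\le\min\{1,Cp\delta^{-M}\}$,
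\[
\bigl|\,|dv|^2-8\lambda^2p^{-2}\bigr|\le C\lambda^2p^{-1}\delta^{-M}.
\]
The same bound holds for $q\ge1/64$. As $\int_{\T^2}p^{-1}dw\le C\delta^{-n}$, we obtain (iii).
\end{proof}

\begin{remark}
The series is needed because the target metric must be smooth. For $f=0$, the tension at $r=\lambda$ has size $|\Delta\log\lambda|$, which is not uniformly bounded. A finite number of corrections would control only finitely many derivatives of $\res(v)$.
\end{remark}

\section{Construction of the harmonic maps}\label{sec:maps}

We now turn the maps of Proposition~\ref{prop:family} into exact harmonic maps with a common target. With Section~\ref{sec:curved} in mind, we allow the domain to be $\T=\R^n/\Lambda$, where $\Lambda$ has a basis in a small fixed neighborhood of the standard one. All constants are uniform in such $\Lambda$. Let
\[
A=\C^n/(\Lambda+i\Lambda),
\]
with coordinates $\xi+i\eta$. We write $z$ for points of $\stwo$, and $h_0$ for the product of the flat and round metrics.

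\subsection{A potential for one map}

Let $v:\T\to\stwo$ be smooth, with residual $(\tau,F,G)$. By \eqref{eq:stress}, $F$ has mean zero. Let $U$ be the mean-zero solution of $\Delta U=-F$, and put
\[
\sigma_{ij}=\p_iU_j+\p_jU_i,\qquad
B_{ij}(\xi,z)=\sigma_{ij}(\xi)+\frac2n\langle\tau(\xi),z\rangle I_{ij}.
\]
For $n=3$, the tensor $B$ is the real metric correction of \cite[Theorem~2.1]{JLY}. We define a function on $A\times\stwo$ by
\begin{equation}\label{eq:Psi}
\Psi_v=\chi(16|\eta|^2)\Bigl(B_{ij}(\xi,z)\eta^i\eta^j-\frac{4}{n(n+2)}|\eta|^2\langle G(\xi),\eta\rangle\Bigr),
\end{equation}
extended by zero outside $\{|\eta|\le1/4\}$. It depends linearly on $\res(v)$. Elliptic estimates on $\T$ give, for every $\ell$,
\begin{equation}\label{eq:linear}
\|\Psi_v\|_{C^\ell}\le C_\ell\|\res(v)\|_{C^\ell},\qquad
\|\Psi_v-\Psi_{v'}\|_{C^\ell}\le C_\ell\|\res(v)-\res(v')\|_{C^\ell}.
\end{equation}

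\begin{lemma}\label{lem:potential}
Suppose that $h=h_{\Psi_v}$ is positive definite. Then the map $u(x)=(x+i0,v(x))$ is harmonic from $\T$ into $(A\times\stwo,h)$, and
\begin{equation}\label{eq:density}
|du|_h^2=|dv|^2+n+\tr\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Write a tangent vector as $V=(V_\xi,V_\eta,V_z)$, so that $JV=(-V_\eta,V_\xi,JV_z)$. Let $D=-4G/(n(n+2))$. We expand \eqref{eq:hPsi} for bounded $V$, discarding terms that are $O(|\eta|^2+|V_\eta|^2)$. All of $\nabla^2\Psi_v(V,V)$ is discarded, and computing $\nabla^2\Psi_v(JV,JV)$ leaves
\begin{equation}\label{eq:expansion}
\begin{aligned}
h(V,V)={}&|V_\xi|^2+|V_z|^2+B(V_\xi,V_\xi)+\frac4n\langle\tau,JV_z\rangle\langle\eta,V_\xi\rangle\\
&+\langle D,\eta\rangle|V_\xi|^2+2\langle D,V_\xi\rangle\langle\eta,V_\xi\rangle+O(|\eta|^2+|V_\eta|^2).
\end{aligned}
\end{equation}
We show that the tension of $u$ is orthogonal to three sets of directions, which together span the tangent space.

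First vary $\eta$, keeping $\xi=x$ and $z=v(x)$. By \eqref{eq:expansion}, the part of the energy density that is linear in the variation is
\[
\frac4n\langle G,\eta\rangle+(n+2)\langle D,\eta\rangle=0.
\]

Next vary $z$, keeping $\xi=x$ and $\eta=0$. The energy density is $|dz|^2+n+\tr\sigma+2\langle\tau,z\rangle$. Its first variation at $z=v$, in a direction $\psi$ tangent to the sphere, has integral
\[
\int_\T2\langle dv,d\psi\rangle+2\langle\tau,\psi\rangle=0.
\]

It remains to consider the directions $\p_ju$. Since $\langle\tau,v\rangle=0$, we have $u^*h=v^*g_{\stwo}+I+\sigma$. This proves \eqref{eq:density}. By \eqref{eq:stress}, it also gives
\[
h(\tau(u),\p_ju)=F_j+\p_i\sigma_{ij}-\tfrac12\p_j\tr\sigma=F_j+\Delta U_j=0.\qedhere
\]
\end{proof}

\subsection{A tree of scale functions}\label{sec:tree}

We define a rooted tree $\cT$. For $k\ge1$, a vertex of level $k$ is a union $Q$, possibly empty, of closed dyadic cubes of side $2^{-k}$ in $\T^m$. The level is regarded as part of the vertex. There are $2^{2^{km}}$ vertices of level $k$. For $k\ge2$, the parent $Q^-$ is the union of the dyadic parents of the cubes of $Q$. All vertices of level one have the root as parent, and the root has level zero.

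For $Q$ of level $k\ge1$, mollification gives a smooth function $\theta_Q:\T^m\to[0,1]$ such that
\begin{gather*}
\theta_Q=1\ \text{ on }\{\dist(\cdot,Q)\le2^{-k}\},\qquad
\spt\theta_Q\subset\{\dist(\cdot,Q)\le2^{1-k}\},\\
|\p^\alpha\theta_Q|\le A_\alpha2^{k|\alpha|},
\end{gather*}
with $A_\alpha$ depending only on $m$ and $\alpha$. These are the constants used in the definition of admissibility. If $Q$ is empty, we take $\theta_Q=0$.

Let $0<c\le1/4$. If $Q_1,\dots,Q_k=Q$ is the path from the root to $Q$, set
\[
\delta_Q=c\Bigl(1-\sum_{j=1}^k2^{-j}\theta_{Q_j}\Bigr).
\]
At the root, set $\delta_Q=c$. Then $c2^{-k}\le\delta_Q\le c$. On $\spt\theta_{Q_j}$ we have $\theta_{Q_i}=1$ for all $i<j$, so
\begin{equation}\label{eq:small}
\delta_Q\le c2^{1-j}\quad\text{on }\spt\theta_{Q_j}.
\end{equation}
In particular $2^j\le1/\delta_Q$ there. Hence $|\p^\alpha\delta_Q|\le A_\alpha\delta_Q^{-|\alpha|}$, and $\delta_Q$ is admissible.

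Let $v_Q$ be the map that Proposition~\ref{prop:family} assigns to $\delta_Q$. Off $\spt\theta_Q$, the functions $\delta_Q$ and $\delta_{Q^-}$ agree. On $\spt\theta_Q$, both are at most $c2^{1-k}$. Parts (ii) and (iv) of the proposition therefore give
\begin{equation}\label{eq:increment}
\|\res(v_Q)-\res(v_{Q^-})\|_{C^\ell}\le C_\ell\exp\bigl(-\tfrac12(2c)^{-n}2^{kn}\bigr),
\end{equation}
with $C_\ell$ independent of $c$ and $Q$. This includes the root, for which we interpret $\res(v_{Q^-})$ and $\Psi_{v_{Q^-}}$ as zero.

\subsection{One metric for the whole tree}

Let
\[
Y=A\times\bigl(\C/(\Z+i\Z)\bigr)\times\stwo,
\]
with its standard product metric, again denoted by $h_0$. Let $s$ be the coordinate on the middle factor.

\begin{proposition}\label{prop:target}
Let $\cT'$ be a subtree of $\cT$ containing the root. Let $v_Q:\T\to\stwo$, $Q\in\cT'$, be smooth maps satisfying \eqref{eq:increment} with given constants $C_\ell$. If $c$ is small enough in terms of these constants, there are a K\"ahler metric $h_Y=h_\Psi$ on $Y$ and real numbers $s_Q$ such that every map
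\[
u_Q(x)=(x+i0,\ s_Q,\ v_Q(x))
\]
is harmonic into $(Y,h_Y)$ and satisfies \eqref{eq:density}. The numbers $s_Q$ converge along every infinite branch. Each $C^\ell$-norm of $\Psi$ tends to zero as $c\to0$.
\end{proposition}

\begin{proof}
Let $L_0=1/4$ and $L_k=2^{-3-2^{km}}L_{k-1}$, so that $L_k^{-1}\le\exp(C2^{km})$. We choose closed intervals $I_Q\subset\R/\Z$ inductively, of length $L_k$ at level $k$. We require the concentric doubles $2I_Q$ of the children of any vertex to be disjoint, and to lie in the open right half of that vertex's interval. This is possible because their total length is at most $L_{k-1}/4$. Let $s_Q$ be the midpoint of $I_Q$. The intervals along a branch are nested, so their midpoints converge.

Choose smooth functions $\beta_Q$, equal to $1$ on $I_Q$ and supported in $2I_Q$, with $\|\beta_Q\|_{C^\ell}\le C'_\ell L_k^{-\ell}$. Define
\[
\Psi=\sum_{Q\in\cT'}\beta_Q(\operatorname{Re}s)\,\bigl(\Psi_{v_Q}-\Psi_{v_{Q^-}}\bigr).
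\]
Terms of the same level have disjoint supports. By \eqref{eq:linear} and \eqref{eq:increment}, the sum over all levels of their $C^\ell$-norms is at most
\[
C''_\ell\sum_{k\ge0}\exp\bigl(C\ell\,2^{km}-\tfrac12(2c)^{-n}2^{kn}\bigr).
\]
Since $n>m$, this series converges for every $\ell$, and its sum tends to zero with $c$. Thus $\Psi$ is smooth, and $h_\Psi$ is K\"ahler for small $c$.

Near $s=s_Q$, the functions $\beta$ belonging to $Q$ and its ancestors equal $1$, and all the others vanish. The sum telescopes there to $\Psi_{v_Q}$, which is independent of $s$. Near the slice $\{s=s_Q\}$, the metric is therefore the product of $h_{\Psi_{v_Q}}$ with a flat factor. The slice is totally geodesic, and Lemma~\ref{lem:potential} applies.
\end{proof}

\section{The weak limits}\label{sec:limits}

Apply Proposition~\ref{prop:target} with $\Lambda=\Z^n$ to the full tree of Section~\ref{sec:tree}. Fix a small $c$ and the resulting target $(Y,h_Y)$.

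\subsection{The limit along a branch}

Let $K\subset\T^m$ be closed, and let $Q_k$ be the union of the closed dyadic cubes of side $2^{-k}$ that meet $K$. These vertices form a branch of $\cT$. We abbreviate the objects attached to $Q_k$ as $\delta_k,\lambda_k,v_k,\sigma_k,u_k$.

\begin{proposition}\label{prop:limit}
The smooth harmonic maps $u_k:\T^n\to(Y,h_Y)$ form a convergent sequence, with
\[
\nu=8\pi\,\cH^m|_{\{0\}\times K},\qquad
\sing u=\{0\}\times\p K,\qquad
\Sigma=\{0\}\times K.
\]
\end{proposition}

\begin{proof}
On $K$ we have $\delta_k=c2^{-k}$, so $\lambda_k\to0$. Near any point outside $K$, the functions $\theta_{Q_k}$ vanish for large $k$, so $\delta_k$ is eventually independent of $k$.

By Proposition~\ref{prop:family}(iv), $v_k$ is eventually independent of $k$ on each compact subset of $\T^2\times(\T^m\setminus K)$. By part (i), $v_k(w,y)\to o_-$ and $dv_k(w,y)\to0$ when $y\in K$ and $w\ne0$. Part (i) also bounds all derivatives of $v_k$ on compact sets disjoint from $P$. Hence $v_k$ converges smoothly on compact subsets of $\T^n\setminus(\{0\}\times K)$ to a map $v$, with
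\begin{equation}\label{eq:values}
\begin{aligned}
&v(0,y)=o_+&&\text{if }y\notin K,\\
&v(w,y)=o_-,\quad dv(w,y)=0&&\text{if }y\in K,\ w\ne0.
\end{aligned}
\end{equation}

By part (iii), $\int_{\T^2}|dv_k|^2\,dw$ is bounded independently of $k$ and $y$. By \eqref{eq:increment}, $\sigma_k$ converges uniformly. It follows from \eqref{eq:density} that the energies of $u_k$ are bounded. Thus $u_k\weakto u=(x+i0,s_\infty,v)$, where $s_\infty=\lim s_{Q_k}$. Passing to the limit in \eqref{eq:density} off $\{0\}\times K$, we see that the defect measure of $u_k$ is that of $v_k$.

Let $\psi$ be continuous on $\T^n$. For $y\notin K$, the integral $\int_{\T^2}\psi|dv_k|^2\,dw$ eventually equals $\int_{\T^2}\psi|dv|^2\,dw$. For $y\in K$, it tends to $8\pi\psi(0,y)$, by part (iii) and the identity $\int_{\R^2}8\lambda^2(r^2+\lambda^2)^{-2}dw=8\pi$. Dominated convergence in $y$, together with \eqref{eq:values}, gives the formula for $\nu$.

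The map $v$ is smooth off $\{0\}\times K$. It equals $o_-$ almost everywhere near $(0,y)$ if $y$ is interior to $K$. If $y\in\p K$, then by \eqref{eq:values} every neighborhood of $(0,y)$ contains points of continuity at which $v=o_+$, and others at which $v=o_-$. So $v$ has no continuous representative near $(0,y)$. This identifies $\sing u$.

Finally, $\spt\nu$ lies in $\{0\}\times K$ and contains its interior. Therefore $\Sigma=\{0\}\times K$.
\end{proof}

\begin{remark}
If $K$ is a null set, the convergence is strong and $u$ is stationary. We then recover singular sets of the kind found in \cite{JLY}, now in one fixed target. If $\p K$ has positive measure, then $u$ violates \eqref{eq:null} and cannot be stationary.
\end{remark}

\subsection{Restrictions on the singular set}

\begin{proof}[Proof of Theorem~\ref{thm:baire}]
The restriction of $\Theta$ to $M$ is finite and upper semicontinuous. By Baire's theorem, its points of continuity are dense in $M$. We show that $u$ is smooth near any such point $x_0$.

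Let $\Theta_0=\Theta(x_0)$ and $0<\e<1$. Choose $R$ so that $\mu(B_{2R}(x_0))\le(\Theta_0+\e/2)\,\omega_m(2R)^m$. For $x$ close to $x_0$ and $r\le R$, monotonicity gives
\[
\frac{\mu(B_r(x))}{\omega_mr^m}\le\frac{\mu(B_R(x))}{\omega_mR^m}
\le\frac{\mu(B_{R+|x-x_0|}(x_0))}{\omega_mR^m}\le\Theta_0+\e.
\]
If in addition $x\in M$ and $r$ is small, then $\Theta\ge\Theta_0-\e$ on $M\cap B_r(x)$. Since $M$ is $C^1$, we also have $\cH^m(M\cap B_r(x))\ge(1-\e)\omega_mr^m$. Subtracting the lower bound that (R1) gives for $\mu(M\cap B_r(x))$, we obtain
\begin{equation}\label{eq:off}
\mu(B_r(x)\setminus M)\le(2+\Theta_0)\,\e\,\omega_mr^m
\end{equation}
for all $x\in M$ near $x_0$ and all small $r$.

Now let $x$ be any point near $x_0$, and let $x'\in M$ realize the distance $d=\dist(x,M)$. If $r\ge d$, then $B_r(x)\subset B_{2r}(x')$. So \eqref{eq:off} holds at $x$, for small $r$, with an extra factor $2^m$. If $r<d$, then $B_d(x)$ misses $M$, and monotonicity reduces the estimate to the case $r=d$. As $M$ is a Lebesgue null set, we conclude that
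\[
r^{-m}\int_{B_r(x)}|du|^2\le2^m(2+\Theta_0)\,\omega_m\e
\]
for all small balls near $x_0$. For $\e$ small, (R2) shows that $u$ is smooth near $x_0$.
\end{proof}

The remaining restriction is a form of the constancy theorem. It can also be read off from the blow-up formula of \cite{LT}; we include a direct proof.

\begin{lemma}\label{lem:constancy}
If a convergent sequence of stationary harmonic maps $\T^n\to N$ has blow-up set $\Sigma\subset P$, then $\p\Sigma\subset\sing u$.
\end{lemma}

\begin{proof}
Let $B$ be a small ball centered on $P$ in which $u$ is smooth, and embed $N$ isometrically in a Euclidean space. Along a subsequence, the measures $\langle\p_i(u_k-u),\p_j(u_k-u)\rangle\,dx$ converge to a positive semidefinite matrix of measures $\Pi_{ij}$, with trace $\nu$. Then $T(u_k)\,dx\weakto T(u)\,dx+\Xi$, where $\Xi=\Pi-\frac12\nu I$. The tensors $T(u_k)$ and $T(u)$ are divergence free in $B$. Hence so is $\Xi$, and it is supported in $P$.

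Test the equation $\p_i\Xi_{ij}=0$ with $x_l\psi$, where $l\in\{1,2\}$ and $\psi\in C_c^\infty(B)$. Since $x_l=0$ on $P$, this gives $\Xi_{lj}=0$. Thus $\Pi_{11}=\Pi_{22}=\nu/2$. By positivity and $\tr\Pi=\nu$, we get $\Pi_{ij}=0$ whenever $i\ge3$ or $j\ge3$.

The equation now reads $\p_j\nu=0$ for $j\ge3$. So $\nu$ is a constant multiple of $\cH^m$ on $P\cap B$. Therefore $\Sigma\cap B=\spt\nu\cap B$ is either empty or all of $P\cap B$, and $B$ does not meet $\p\Sigma$.
\end{proof}

We can now assemble the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(X,h)$ be the Riemannian product of two copies of $(Y,h_Y)$. Clearly (b) implies (c). Theorem~\ref{thm:baire} and Lemma~\ref{lem:constancy} show that (c) implies (a).

Assume (a), and identify $P$ with $\T^m$. Apply Proposition~\ref{prop:limit} once with $K=\Sigma$ and once with $K=S$. Pairing the two sequences gives a convergent sequence of smooth harmonic maps into $X$. Since $S$ has empty interior, $\p S=S$, and the limit has singular set $\p\Sigma\cup\p S=S$. The defect measures add, so the blow-up set is $\Sigma\cup S=\Sigma$. This proves (b).

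For the last assertion, take $S=\Sigma$ to be the complement of a dense open subset of $P$ of measure less than $\e$.
\end{proof}

\section{The geometry of the blow-up set}\label{sec:curved}

A stationary one-dimensional varifold with density bounded below consists almost everywhere of geodesic intervals, by Allard--Almgren~\cite{AA}. Theorem~\ref{thm:curved} shows that defect measures need not have this structure. The reason is that the axis in our construction can be bent slightly wherever the bubble survives.

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
Let $n=3$. Choose a closed nowhere dense set $K\subset\R/\Z$ of positive measure that contains $0$ and $1/2$. Let $\delta_k,\lambda_k,v_k$ be attached to the branch of $K$, as in Section~\ref{sec:limits}, with $c$ still to be chosen.

The functions $\delta_k$ decrease uniformly to a continuous function $\delta_\infty$ that vanishes exactly on $K$. Off $K$ it is smooth and obeys the admissibility bounds. Put $\lambda_\infty=\exp(-\delta_\infty^{-3})$ and $\kappa_0=\exp(-1/\lambda_\infty)$, both extended by zero on $K$. Every derivative of $\kappa_0$ off $K$ is bounded by a constant times any power of $\lambda_\infty$. Thus $\kappa_0$ is smooth and vanishes to infinite order on $K$.

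Let $\kappa=c_1\kappa_0$ on $[0,1/2]$ and $\kappa=-c_2\kappa_0$ on $[1/2,1]$, where $c_1,c_2\in(0,1]$ are chosen so that $\int_0^1\kappa=0$. Then $\kappa$ is smooth and periodic, and
\begin{equation}\label{eq:kappa}
|\kappa^{(i)}|\le C_{i,l}\,\lambda_\infty^l\le C_{i,l}\,\lambda_k^l\qquad\text{for all }i,l,k,
\end{equation}
with constants independent of $c$.

Set $\alpha(y)=\int_0^y\kappa$ and
\begin{gather*}
\gamma(y)=\int_0^y(\sin\alpha,0,\cos\alpha),\\
\Phi(w,y)=\gamma(y)+w_1\bigl(\cos\alpha(y),0,-\sin\alpha(y)\bigr)+w_2(0,1,0).
\end{gather*}
Then $\Phi(w,y+1)=\Phi(w,y)+\gamma(1)$. Let $\Lambda$ be the lattice generated by $(1,0,0)$, $(0,1,0)$ and $\gamma(1)$. As $c\to0$, the map $\Phi$ converges smoothly on compact sets to the identity. For small $c$, it therefore embeds $\{|w|\le1/3\}\times\R/\Z$ in $\T=\R^3/\Lambda$. The flat metric pulls back to
\[
g=|dw|^2+(1-\kappa(y)w_1)^2\,dy^2.
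\]

Define $\tilde v_k=v_k\circ\Phi^{-1}$, extended by $o_-$. The tension of $v_k$ with respect to $g$ differs from its Euclidean tension by a polynomial in $v_k$ and its first two derivatives. By \eqref{eq:kappa}, the coefficients of this polynomial, and all their derivatives, are $O(\lambda_k^l)$ for every $l$. By Proposition~\ref{prop:family}(i), each derivative of $v_k$ is bounded by a fixed power of $\lambda_k^{-1}$. Together with Proposition~\ref{prop:family}(ii), this shows that every derivative of $\res(\tilde v_k)\circ\Phi$ is $O(\lambda_k^{1/2})$, uniformly in $k$ and $c$.

Moreover, $\tilde v_k=\tilde v_{k-1}$ except at points $\Phi(w,y)$ with $y\in\spt\theta_{Q_k}$. Hence \eqref{eq:increment} holds along the branch. For small $c$, Proposition~\ref{prop:target} turns the maps $\tilde v_k$ into smooth harmonic maps into one compact K\"ahler manifold.

The energy measures of $v_k$ for $g$ and for the Euclidean metric differ by a factor $1+O(|w|)$. The proof of Proposition~\ref{prop:limit} therefore gives a convergent sequence with
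\[
\nu=8\pi\,\cH^1|_{\gamma(K)},\qquad\sing u=\Sigma=\gamma(K).
\]
Since $\gamma$ has unit speed, $\cH^1(\Sigma)>0$.

Finally, $\kappa$ vanishes only on the nowhere dense set $K$. So $\alpha$ is strictly increasing on $[0,1/2]$ and strictly decreasing on $[1/2,1]$, and $|\alpha|<\pi/2$ for small $c$. Each of the two corresponding arcs of $\gamma$ is thus a strictly convex or strictly concave planar graph, and meets any line in at most two points. A line segment in $\R^3$ meets only finitely many $\Lambda$-translates of these arcs. Hence every geodesic segment of $\T$ meets $\Sigma$ in a finite set.
\end{proof}

\end{document}
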